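\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\bd}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[Optimal smoothing by powers of the Gauss curvature]{Optimal smoothing of convex bodies by powers of the Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much regularity an arbitrary convex body in $\R^{n+1}$ gains under the $\alpha$-Gauss curvature flow. For $\frac1{n-1}<\alpha<\frac1{n-2}$, its boundary instantly becomes of class $C^{1,\beta}$ with $\beta=\frac{1-(n-2)\alpha}{n\alpha-1}$. For surfaces, this gives $\beta=\frac1{2\alpha-1}$ for every $\alpha>1$. At the critical power $\alpha=\frac1{n-2}$, which includes the Gauss curvature flow in $\R^4$, the normal has the modulus of continuity $1/|\log r|$. Examples with a stationary point on a ridge show that neither modulus can be improved.
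\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and $\alpha>0$, and let $f$ be a smooth positive function on $\Sn$. Closed convex hypersurfaces $\Sigma_t=F(M^n,t)\subset\R^{n+1}$ move by the (anisotropic) $\alpha$-Gauss curvature flow when
\begin{equation}\label{eq:flow}
\frac{\bd}{\bd t}F=-f(\nu)\,K^\alpha\,\nu ,
\end{equation}
where $K$ is the Gauss curvature and $\nu$ is the outward unit normal. The main case is $f\equiv1$. The boundary $\Sigma_0$ of any convex body generates a unique generalized solution on a maximal interval $[0,T)$; see Definition \ref{def:sol}.

The equation is degenerate, and its solutions need not become smooth. This paper concerns the \emph{optimal regularity} of $\Sigma_t$ at positive times, when nothing but convexity is assumed on $\Sigma_0$. The following is known.

\begin{theorem}[\cite{An99,KLR,CKL,DS}]\label{thm:known}
Let $f\equiv1$ and $0<t<T$. If $(n-1)\alpha\leq1$, then $\Sigma_t$ is of class $C^{1,1}$. If $(n-2)\alpha<1$, then $\Sigma_t$ is of class $C^{1,\beta}$ for some $\beta>0$.
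\end{theorem}

For $(n-2)\alpha>1$, edges may persist. The optimal regularity thus remains to be found in the range
\begin{equation}\label{eq:range}
(n-2)\alpha\leq1<(n-1)\alpha .
\end{equation}
This range contains all powers $\alpha>1$ in $\R^3$, and the classical Gauss curvature flow in $\R^4$. Our main result settles the problem in the whole range. We define
\begin{equation}\label{eq:omega}
\omega(r)=\begin{cases}
\ r^\beta,\quad \beta=\dfrac{1-(n-2)\alpha}{n\alpha-1}, &\text{if }(n-2)\alpha<1,\\[3mm]
\ \dfrac1{\log(2+1/r)} &\text{if }(n-2)\alpha=1 .
\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}.
\begin{enumerate}
\item[(a)] Let $\Sigma_t$ be the solution of \eqref{eq:flow} starting from the boundary of any convex body. For $0<t<T$, the hypersurface $\Sigma_t$ is of class $C^1$, and
\begin{equation}\label{eq:main}
|\nu(X)-\nu(X')|\leq C\,\omega(|X-X'|)\qquad\text{for all }X,X'\in\Sigma_t ,
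\end{equation}
where $C$ depends only on $n,\alpha,f,t,T$, and $\diam(\Sigma_0)$.
\item[(b)] Let $\tilde\omega$ be a positive nondecreasing function with $\tilde\omega(r)/\omega(r)\to0$ as $r\to0$. Then there are a solution $\Sigma_t$ and a time $t_0>0$ such that, for every $t\in(0,t_0]$ and every $C$, the inequality \eqref{eq:main} fails with $\tilde\omega$ in place of $\omega$.
\end{enumerate}
\end{theorem}

For example, convex surfaces moving with speed $K^2$ become $C^{1,1/3}$ and in general no better. The Gauss curvature flow in $\R^4$ has solutions which, during a time interval, belong to no class $C^{1,\epsilon}$.

Shrinking solutions of \eqref{eq:flow} solve the $L_p$ Minkowski problem with $p=1-1/\alpha$. We therefore obtain the following.

\begin{corollary}\label{cor:Lp}
Let $p<1$ and $2-n<p\leq3-n$. Suppose that a convex body in $\R^{n+1}$ contains the origin, possibly on its boundary, and that its support function $h$ and surface area measure $\mathcal S$ satisfy $h^{1-p}d\mathcal S=g\,d\sigma$. Here $g$ is smooth and positive, and $\sigma$ is the spherical measure. Then the boundary is of class $C^{1,\beta}$ with $\beta=\frac{3-n-p}{n+p-1}$ if $p<3-n$. If $p=3-n$, its normal has the modulus of continuity $C/\log(2+1/r)$.
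\end{corollary}

\medskip

Firey \cite{Fi} proposed the Gauss curvature flow as a model for the wearing of stones. Smooth strictly convex solutions shrink to points by the works of Tso \cite{Ts}, Chow \cite{Ch85}, and Andrews \cite{An00}; the last of these also treats anisotropic speeds and non-smooth initial data. For $f\equiv1$ and $\alpha>\frac1{n+2}$ the limiting shape is round. See Andrews \cite{An99}, Guan-Ni \cite{GN}, Andrews-Guan-Ni \cite{AGN}, and Brendle-Choi-Daskalopoulos \cite{BCD}.

Hamilton \cite{Ha} observed that flat sides persist under the flow. Their free boundaries were studied, under non-degeneracy assumptions on the initial data, in \cite{DH,DL,KLR,HWZ}. For general initial data, the $C^{1,1}$ estimate is due to Andrews \cite{An99} for $n=2$ and $\alpha=1$, to Kim-Lee-Rhee \cite{KLR} for $n=2$ and $\frac12<\alpha\leq1$, and to Choi-Kim-Lee \cite{CKL} for $\alpha\leq\frac1{n-1}$. The paper \cite{CKL} also deduces from the flow the $C^{1,1}$ regularity in the $L_p$ Minkowski problem for $p\leq2-n$. For $C^1$ regularity in that problem, see Bianchi-B\"or\"oczky-Colesanti \cite{BBC}.

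The closest earlier work in the range \eqref{eq:range} is that of Daskalopoulos and Savin \cite{DS}. They identified the critical power $\frac1{n-2}$, proved $C^{1,\beta}$ regularity below it, and obtained a modulus of logarithmic type at it. Their method allows bounded measurable coefficients, and it does not determine the optimal exponent for \eqref{eq:flow}.

\smallskip
\noindent{\em Discussion on the proof:}
\smallskip

We use two ideas from the work of Choi, Daskalopoulos, and Lee \cite{CDL} on translators with flat sides in $\R^3$. The first is to put a convex function of the position vector into a Pogorelov type computation, so that it supplies the dominant curvature term. The second is to pass from the Monge-Amp\`ere equation to a \emph{separable} inequality between pure second derivatives, and to integrate it with H\"older's inequality over thin rectangles.

The first idea leads to the bound $K^\alpha r_n\leq C$, where $r_1\leq\dots\leq r_n$ are the principal radii. For $\alpha\leq1$ the computation is short, and it is of the same kind as those in \cite{CDL,CKL}. For $\alpha>1$ a gradient term has the wrong sign, and this is the main difficulty. For surfaces we overcome it by differentiating the support function in a \emph{space-time} direction, chosen to maximize the second derivative. The Harnack inequality guarantees that this maximum is finite. The remaining error is absorbed by a negative power of the Harnack quantity.

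The curvature bound implies $r_1r_2^{q-1}\geq c$, where $q=n-1/\alpha$. Hence the support function satisfies $v_{11}v_{22}^{q-1}\geq c$ on two-dimensional planes, and the second idea applies. One rectangle gives the H\"older exponent. At the critical power, a geometric sequence of rectangles gives the logarithm.

\smallskip
\noindent{\em Outline of the paper:}
\smallskip

Section 2 fixes the notation. Section 3 contains the curvature bound, and section 4 converts it into a modulus of continuity for the normal. In section 5 we construct a barrier which keeps a point of a ridge at rest, and we complete the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:Lp}.

\begin{remark}[Flat sides are not the worst case]
Near the non-degenerate moving boundary of a flat side, a solution is exactly of class $C^{1,\frac{\alpha}{n\alpha-1}}$; see \cite{HWZ} and the examples in \cite{CKL}. In the range \eqref{eq:range} this exponent is strictly larger than $\beta$. The optimal regularity is instead determined by ridges which are flat in $n-1$ directions.
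\end{remark}

\noindent{\em Discussion on larger powers:}
\smallskip

For $(n-2)\alpha>1$ our barrier also produces closed solutions with a persistent edge; see Remark \ref{rmk:edge}. So there is no estimate of the form \eqref{eq:main} for these powers. We do not know whether the curvature bound of section 3 holds when $n\geq3$ and $\alpha>1$. We also note that our examples are not self-similar, and we do not claim that Corollary \ref{cor:Lp} is sharp.

\section{Notation}

A convex body is a compact convex set with non-empty interior. The body bounded by $\Sigma$ is denoted by $\hat\Sigma$. Throughout the paper,
\[
q=n-\frac1\alpha .
\]
Thus \eqref{eq:range} means $1<q\leq2$, and $\beta=\frac2q-1$.

\begin{definition}[Solutions]\label{def:sol}
A smooth closed hypersurface with positive principal curvatures has a unique evolution by \eqref{eq:flow} in the same class, which shrinks to a point in finite time \cite{An00}. We call it a \emph{smooth solution}. Given any convex body $\hat\Sigma_0$, take smooth solutions $\Sigma^i_t$ with $\hat\Sigma^i_0\to\hat\Sigma_0$ in the Hausdorff distance. By the comparison principle and the scaling invariance of the flow, their extinction times converge to some $T>0$, and $\hat\Sigma^i_t$ converges to a continuous family of convex bodies $\hat\Sigma_t$, $0\leq t<T$. The limit is independent of the approximation and satisfies the comparison principle. This is the generalized solution of \cite{An00}, and we call it \emph{the solution} starting from $\Sigma_0$.
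\end{definition}

\begin{notation}[Support function]\label{not:support}
Let $\Sigma_t$ be a smooth solution.
\begin{enumerate}
\item We set $h(p,t)=\max_{X\in\Sigma_t}\langle X,p\rangle$ for $p\in\R^{n+1}$. Then $Dh(p,t)$ is the point of $\Sigma_t$ with normal $p/|p|$. For $|p|=1$, the eigenvalues of $D^2h$ on $p^\perp$ are the principal radii $r_1\leq\dots\leq r_n$.
\item We define
\[
S=-t\,h_t,\qquad P=\frac{tS_t}{S}=1+t\,\bd_t\log(-h_t).
\]
On $\Sn$ we have $S=tfK^\alpha$. The functions $S$ and $P$ are homogeneous in $p$ of degrees one and zero. They are smooth up to $t=0$, where $S=0$ and $P=1$.
\item A choice of orthonormal coordinates gives a \emph{chart} $p=(y,-1)$, $y\in\R^n$. We write $v(y,t)=h((y,-1),t)$, and we regard $S$ and $P$ as functions of $(y,t)$. The indices $i,j,k,l$ run from $1$ to $n$ and denote derivatives in $y$. The index $0$ denotes $\bd_0=t\bd_t$, the derivative in $\log t$.
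\end{enumerate}
\end{notation}

In a chart we have $S=-v_0$ and $SP=-v_{00}$. Since $K^{-1}=|p|^{n+2}\det D^2v$, the flow takes the form
\begin{equation}\label{eq:chart}
\log S=-\alpha\log\det D^2v+\psi ,
\end{equation}
where $\psi=\log t+\log f(p/|p|)+(1-(n+2)\alpha)\log|p|$. Observe that
\begin{equation}\label{eq:psi}
\psi_0=1,\qquad |\psi_1|\leq C|p|^{-1},\qquad|\psi_{11}|\leq C|p|^{-2},
\end{equation}
with $C=C(n,\alpha,f)$ independent of the chart.

\begin{notation}[Linearized operator]
Let $(v^{ij})$ be the inverse of $(v_{ij})$. For covectors $U,Z$ we put $\langle U,Z\rangle_\cL=\alpha Sv^{ij}U_iZ_j$, with norm $\|\cdot\|_\cL$. We define
\[
\cL=\bd_0-\alpha Sv^{ij}\bd_i\bd_j,\qquad \tL=\cL-2\langle\nabla\log S,\nabla\,\cdot\,\rangle_\cL .
\]
For a symmetric matrix $Y$ we write $\tr Y=v^{ij}Y_{ij}$ and $|Y|^2=v^{ik}v^{jl}Y_{ij}Y_{kl}$.
\end{notation}

\section{Curvature bound}

In this section $\Sigma_t$ is a smooth solution with extinction time $T$, and the origin lies in $\hat\Sigma_0$. The constants depend only on $n,\alpha$, and $f$.

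Let $\xi$ be a constant linear combination of $\bd_0,\dots,\bd_n$, and let $Y_{ij}=v_{\xi ij}$. Differentiating \eqref{eq:chart} once in the direction $\xi$ gives
\begin{equation}\label{eq:first}
\alpha S\tr Y=S\psi_\xi-S_\xi,\qquad\text{that is,}\qquad\cL v_\xi=-S\psi_\xi .
\end{equation}
A second differentiation gives
\begin{equation}\label{eq:second}
\cL v_{\xi\xi}=-\frac{S_\xi^2}{S}-\alpha S|Y|^2-S\psi_{\xi\xi}.
\end{equation}
In particular, \eqref{eq:first} yields
\begin{equation}\label{eq:LS}
\cL S=S,\qquad \cL (v_1^2)=-2v_1S\psi_1-2\alpha Sv_{11}.
\end{equation}

The first lemma contains the Harnack inequality of Chow \cite{Ch91} and Andrews \cite{An94}. We include its proof because the differential inequality is needed later.

\begin{lemma}[Harnack quantity]\label{lem:harnack}
We have
\[
\tL P\geq P^2-P,\qquad P\geq\frac1{n\alpha+1},\qquad S\leq\frac{T\diam(\Sigma_0)}{T-t}\,|p| .
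\]
\end{lemma}

\begin{proof}
Take $\xi=\bd_0$. Then $\alpha\tr Y=1-P$, and \eqref{eq:second} reads $\cL(SP)=S(P^2+\alpha|Y|^2)$. Since $\cL(SP)=S\tL P+SP$ and $n|Y|^2\geq(\tr Y)^2$, we get
\[
\tL P\geq P^2-P+\frac{(P-1)^2}{n\alpha}=\frac{(P-1)\big((n\alpha+1)P-1\big)}{n\alpha}.
\]
The right hand side is positive when $P<\frac1{n\alpha+1}$, and $P=1$ at $t=0$. The maximum principle gives the second claim. In particular, $S$ increases in time. So for $|p|=1$,
\[
\diam(\Sigma_0)\geq\int_t^TS(p,s)\,\frac{ds}s\geq S(p,t)\,\frac{T-t}T .\qedhere
\]
\end{proof}

\begin{theorem}[Curvature bound]\label{thm:curv}
Suppose that $\alpha\leq1$ or $n=2$. Then, on $\Sigma_t$,
\[
t\,fK^\alpha\,r_n\leq C\Big(\frac{T\diam(\Sigma_0)}{T-t}\Big)^2 .
\]
\end{theorem}

\begin{proof}
Fix $t_1<T$ and a unit vector $e$, and set $N=T\diam(\Sigma_0)/(T-t_1)$. It is enough to show that
\begin{equation}\label{eq:goal}
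Sh_{ee}\leq CN^2\qquad\text{on }\Sn\times[0,t_1].
\end{equation}
The functions $Sh_{ee}$, $S_e$, $h_e$, and $P$ are homogeneous of degree zero, and $|h_e|\leq N$. We call $(p,t)\in\Sn\times[0,t_1]$ \emph{trivial} if $t=0$ or $p=\pm e$. At a trivial point, $Sh_{ee}=0$ and $|S_e|\leq N$. Every other point lies in a chart with $e=e_1$. In such a chart, \eqref{eq:psi} and Lemma \ref{lem:harnack} give
\begin{equation}\label{eq:lower}
|v_1|\leq N,\qquad S|\psi_1|\leq CN,\qquad S^2|\psi_{11}|\leq CN^2 .
\end{equation}

\medskip
\noindent\textit{Step 1 : The case $\alpha\leq1$.}
Consider a maximum point of $Sh_{ee}+\alpha^{-1}h_e^2$ on $\Sn\times[0,t_1]$. If it is trivial, then \eqref{eq:goal} follows. Otherwise we work in a chart. With $Y_{ij}=v_{1ij}$, the identities \eqref{eq:second} and \eqref{eq:LS} give
\[
\cL(Sv_{11})=Sv_{11}-S_1^2-\alpha S^2|Y|^2-2\alpha Sv^{ij}S_iv_{11j}-S^2\psi_{11}.
\]
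To evaluate this, we keep $\bd_1$ and replace $\bd_2,\dots,\bd_n$ by constant vectors so that $(v_{ij})$ is diagonal at the maximum point. For $i\geq2$, the vanishing of the gradient then says that $Sv_{11i}=-S_iv_{11}$. Moreover,
\[
|Y|^2\geq\frac{v_{111}^2}{v_{11}^2}+2\sum_{i\geq2}\frac{v_{11i}^2}{v_{11}v_{ii}} .
\]
Hence the terms with $i\geq2$ cancel, and we are left with
\[
\cL(Sv_{11})\leq Sv_{11}-(1-\alpha)S_1^2-\alpha\Big(S_1+\frac{Sv_{111}}{v_{11}}\Big)^2+CN^2\leq Sv_{11}+CN^2 .
\]
By \eqref{eq:LS}, at the maximum point we have
\[
0\leq\cL(Sv_{11}+\alpha^{-1}v_1^2)\leq-Sv_{11}+CN^2 .
\]
This proves \eqref{eq:goal} for $\alpha\leq1$.

\medskip
\noindent\textit{Step 2 : A space-time second derivative.}
From now on $n=2$ and $\alpha>1$. We define
\[
B=S_e+h_e,\qquad W=Sh_{ee}+\frac{B^2}{P}.
\]
In a chart with $e=e_1$ we have $W=SG$, where $G=v_{11}+B^2/(SP)>0$. For a constant $\tau$ and $\xi=\bd_1+\tau\bd_0$,
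\begin{equation}\label{eq:G}
G=v_{\xi\xi}-2\tau v_1+\frac{(B+\tau SP)^2}{SP}.
\end{equation}
Fix a point of the chart with $0<t\leq t_1$, and let $\tau$ be the value of $-B/(SP)$ there. All computations in Steps 2 and 3 are made at this point. The last term of \eqref{eq:G} vanishes there together with its first derivatives, and $G=v_{11}+\tau^2SP$. Put
\[
Y_{ij}=v_{\xi ij},\qquad Z_i=v_{\xi0i}-v_{1i}=-(B+\tau SP)_i .
\]
We apply $\cL$ to \eqref{eq:G} and use \eqref{eq:first} and \eqref{eq:second}. Dropping the term $-S_\xi^2/S$, we obtain
\begin{equation}\label{eq:LG}
\cL G\leq-\alpha S|Y|^2-\frac{2\|Z\|_\cL^2}{SP}-S\psi_{11}+2\tau S\psi_1 .
\end{equation}

Let $\mathring Y_{ij}=Y_{ij}-\frac12(\tr Y)v_{ij}$ and $\mu=\frac12\tr Y-\tau$. Differentiating \eqref{eq:G} gives
\[
G_i=Y_{1i}+\tau Z_i-\tau v_{1i}=\mathring Y_{1i}+\tau Z_i+\mu v_{1i}.
\]
The square of a trace-free symmetric $2\times2$ matrix is a multiple of the identity. Hence
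\[
v^{ij}\mathring Y_{1i}\mathring Y_{1j}=\tfrac12|\mathring Y|^2v_{11}\leq\tfrac12|Y|^2v_{11}.
\]
This is where the dimension is used. The Cauchy-Schwarz inequality now yields
\[
\|\nabla G-\mu\nabla v_1\|_\cL^2\leq(v_{11}+\tau^2SP)\Big(\frac{\alpha S|Y|^2}2+\frac{\|Z\|^2_\cL}{SP}\Big).
\]
The first factor on the right is $G$. So \eqref{eq:LG} implies
\begin{equation}\label{eq:LG2}
\cL G\leq-\frac2G\|\nabla G-\mu\nabla v_1\|_\cL^2-S\psi_{11}+2\tau S\psi_1 .
\end{equation}

\medskip
\noindent\textit{Step 3 : The inequality for $W$.}
Let $U=\nabla W-S\mu\nabla v_1$. Since $S\nabla G=\nabla W-W\nabla\log S$, we have
\begin{align*}
-\frac{2S}G\|\nabla G-\mu\nabla v_1\|_\cL^2&=-\frac2W\|U-W\nabla\log S\|^2_\cL\\
&\leq4\langle U,\nabla\log S\rangle_\cL-2W\|\nabla\log S\|_\cL^2,\\
-2\langle\nabla S,\nabla G\rangle_\cL&=-2\langle\nabla W,\nabla\log S\rangle_\cL+2W\|\nabla\log S\|_\cL^2 .
\end{align*}
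We insert these and \eqref{eq:LG2} into $\cL W=W+S\cL G-2\langle\nabla S,\nabla G\rangle_\cL$. The terms $\|\nabla\log S\|^2_\cL$ cancel. Since $\langle\nabla v_1,\nabla\log S\rangle_\cL=\alpha S_1$, the result is
\begin{equation}\label{eq:LW}
\tL W\leq W-4\alpha S\mu\,S_1-S^2\psi_{11}+2(S\tau)(S\psi_1).
\end{equation}

Next, $S\tau=-B/P$ and $S_\xi=S_1+\tau SP=-v_1$. Thus \eqref{eq:first} gives $\alpha S\tr Y=S\psi_1+v_1-B/P$, and so
\[
4\alpha S\mu=2(S\psi_1+v_1)+(4\alpha-2)\frac BP .
\]
We substitute this and $S_1=B-v_1$ into \eqref{eq:LW}. By \eqref{eq:lower} and the lower bound for $P$,
\[
\tL W\leq W-(4\alpha-2)\frac{B^2}P+CN(|B|+N).
\]
On the other hand, \eqref{eq:LS} gives
\[
\tL(v_1^2)=-2v_1S\psi_1-2\alpha Sv_{11}-4\alpha v_1S_1\leq-2\alpha Sv_{11}+CN(|B|+N).
\]
Both $4\alpha-2$ and $2\alpha$ are at least $2$, and $B^2\leq WP$. Adding the two inequalities, we find a constant $C_1$ such that
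\begin{equation}\label{eq:sum}
\tL(W+v_1^2)\leq-W+C_1N\sqrt{WP}+C_1N^2 .
\end{equation}

\medskip
\noindent\textit{Step 4 : Absorbing the Harnack quantity.}
We have no upper bound for $P$. However, Lemma \ref{lem:harnack} and the convexity of $s\mapsto s^{-1/2}$ imply
\begin{equation}\label{eq:LP}
\tL P^{-\frac12}\leq-\tfrac12P^{\frac12}+\tfrac12P^{-\frac12}.
\end{equation}
Let $M$ be the maximum of $W$ on $\mathbb S^2\times[0,t_1]$. On the same set, consider a maximum point of
\[
\Theta=W+h_e^2+2C_1N\sqrt M\,P^{-\frac12}.
\]
If this point is trivial, then $W\leq CN^2$ there. Otherwise, \eqref{eq:sum} and \eqref{eq:LP} show that at this point
\[
0\leq\tL\Theta\leq-W+C_1N^2+C_1N\sqrt M\,P^{-\frac12}.
\]
Since $P^{-1}\leq2\alpha+1$, in both cases we get $M\leq\max\Theta\leq CN^2+CN\sqrt M$. Therefore $M\leq CN^2$, which implies \eqref{eq:goal}.
\end{proof}

We will use Theorem \ref{thm:curv} only through the following consequence.

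\begin{lemma}[The two smallest radii]\label{lem:pinch}
Assume \eqref{eq:range}. Then, on $\Sigma_t$,
\[
r_1r_2^{\,q-1}\geq a:=\Big(\frac{t\,(T-t)^2}{C\,T^2\diam(\Sigma_0)^2}\Big)^{\frac1\alpha}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:range}, either $n=2$ or $\alpha\leq1$. So Theorem \ref{thm:curv} gives $r_1\cdots r_n=K^{-1}\geq a\,r_n^{1/\alpha}$. As $r_3\cdots r_n\leq r_n^{n-2}$ and $q\leq2$, we obtain $r_1r_2\geq a\,r_n^{2-q}\geq a\,r_2^{2-q}$.
\end{proof}

\section{Modulus of continuity of the normal}

The flow plays no role in this section, and $q\in(1,2]$ is fixed. We begin with the integral estimate for the separable inequality. It is modeled on the gradient bound in section 5 of \cite{CDL}.

\begin{lemma}[Height over a rectangle]\label{lem:box}
Let $w$ be a smooth convex function with $w_{11}w_{22}^{q-1}\geq c_0>0$ on a rectangle $\{|y_1-\bar y_1|\leq\ell,\ |y_2-\bar y_2|\leq\rho\}$. Suppose that $w\leq l+E$ on the rectangle, where $E$ is a constant and $l$ is an affine function with $l(\bar y)=w(\bar y)$. Then
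\[
8E\geq c_0^{\frac1q}\,\ell^{\frac2q}\rho^{2-\frac2q}.
\]
\end{lemma}

\begin{proof}
We may assume $\bar y=0$ and $l=0$. By convexity $w(y)\geq-w(-y)$, so $|w|\leq E$. Hence $|w_1|\leq4E/\ell$ and $|w_2|\leq4E/\rho$ on $Q=\{|y_1|\leq\ell/2,\ |y_2|\leq\rho/2\}$. Integrating in $y_1$ and in $y_2$, respectively, shows that the averages of $w_{11}$ and $w_{22}$ over $Q$ are at most $8E/\ell^2$ and $8E/\rho^2$. By H\"older's inequality,
\[
c_0^{\frac1q}\leq\frac1{|Q|}\int_Qw_{11}^{\frac1q}\,w_{22}^{1-\frac1q}\,dy\leq\Big(\frac{8E}{\ell^2}\Big)^{\frac1q}\Big(\frac{8E}{\rho^2}\Big)^{1-\frac1q}.\qedhere
\]
\end{proof}

For $q=2$, the next result rests on a quantitative form of the strict convexity theorem of Aleksandrov and Heinz in the plane; compare \cite{He,Mo}.

\begin{theorem}[Modulus of the normal]\label{thm:modulus}
Let $\Sigma\subset\R^{n+1}$ be a smooth closed hypersurface with positive principal curvatures. Suppose that $\diam(\Sigma)\leq R$ and $r_1r_2^{q-1}\geq a>0$. Then
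\[
|\nu(X)-\nu(X')|\leq C(q,a,R)\,\omega(|X-X'|)\qquad\text{for all }X,X'\in\Sigma .
\]
\end{theorem}

\begin{proof}
Set $d=|X-X'|$ and $L=\frac12|\nu(X)-\nu(X')|$. By continuity we may assume $0<L<1$. We choose coordinates in which the two normals are $(\pm Le_1,-\sqrt{1-L^2})$. In the chart they correspond to the points $y=\pm L(1-L^2)^{-1/2}e_1$, where $v_1$ equals the first coordinates of $X$ and $X'$. Since $v$ is convex,
\[
v_1(Le_1)-v_1(-Le_1)\leq d .
\]
Restrict $v$ to the $(y_1,y_2)$-plane and subtract its tangent plane at the origin. The resulting convex function $w$ satisfies
\begin{equation}\label{eq:w}
w\geq0=w(0),\qquad|Dw|\leq R,\qquad w(y_1,0)\leq dL\quad\text{for }|y_1|\leq L .
\end{equation}

\medskip
\noindent\textit{Step 1 : The separable inequality.}
Let $p=(y,-1)$, and let $\pi$ be the orthogonal projection onto $p^\perp$. For $\zeta\in\R^n\times\{0\}$ we have
\[
v_{\zeta\zeta}=|p|^{-1}D^2h(p/|p|)(\pi\zeta,\pi\zeta),\qquad|\pi\zeta|\geq|p|^{-1}|\zeta| .
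\]
By the min-max principle, the eigenvalues $\mu_1\leq\mu_2$ of $D^2w$ satisfy $\mu_i\geq|p|^{-3}r_i$. Therefore, on $[-1,1]^2$,
\[
w_{11}w_{22}^{q-1}=w_{11}^{2-q}(w_{11}w_{22})^{q-1}\geq\mu_1^{2-q}(\mu_1\mu_2)^{q-1}=\mu_1\mu_2^{q-1}\geq\frac a{27}.
\]

\medskip
\noindent\textit{Step 2 : The case $q<2$.}
We apply Lemma \ref{lem:box} with $\bar y=0$, $l=0$, $\ell=L$, and $\rho=dL/R\leq1$. By \eqref{eq:w} we can take $E=2dL$. Hence $dL\geq c\,L^{2/q}(dL)^{2-2/q}$, which is the desired bound $L\leq C\,d^{\frac2q-1}$.

\medskip
\noindent\textit{Step 3 : The case $q=2$.}
The function $m(s)=w(0,s)/s$ is nondecreasing for $s>0$, with values in $[0,R]$. Let $0<\rho\leq\frac16$. For $|y_1|\leq L/2$ and $\rho\leq y_2\leq3\rho$, convexity and \eqref{eq:w} give
\[
w(y_1,y_2)\leq\tfrac12w(2y_1,0)+\tfrac12w(0,2y_2)\leq\tfrac12dL+y_2\,m(6\rho).
\]
We apply Lemma \ref{lem:box} on this rectangle, with $\bar y=(0,2\rho)$ and $l=y_2\,m(2\rho)$. It yields
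\[
\tfrac12dL+3\rho\big(m(6\rho)-m(2\rho)\big)\geq c_1L\rho
\]
for some $c_1=c_1(a)>0$. Thus $m(6\rho)-m(2\rho)\geq c_1L/6$ whenever $d/c_1\leq\rho\leq\frac16$. We add these inequalities over all admissible $\rho$ of the form $3^{-j}/6$. The sum telescopes, and we obtain
\[
\frac{c_1L}6\,\log_3\frac{c_1}{6d}\leq R .
\]
Together with $L\leq1$, this gives $L\leq C/\log(2+1/d)$.
\end{proof}

\section{Waiting time on a ridge}

In this final section we construct solutions for which a point of a sharp ridge does not move for a positive time. Since $\hat\Sigma_t\subset\hat\Sigma_0$, the ridge cannot become rounder at such a point. The construction works for all $q>1$. We write $y=(y_1,y')\in\R\times\R^{n-1}$ and $\rho=|y'|$, and we denote points of $\R^{n+1}$ by $(x,z)\in\R^n\times\R$.

Fix a smooth convex $1$-Lipschitz function $\chi$ on $[0,\infty)$ with $\chi=0$ on $[0,\frac14]$ and $\chi''>0$ on $(\frac14,\infty)$. For $s\in\R$ and $\rho\geq0$, set
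\[
\Phi(s,\rho)=\chi\big(\sqrt{s^2+\rho^2}\big)+(1+\rho^q)^{\frac1q}-1 .
\]
This function is nonnegative, convex, Lipschitz, and nondecreasing in $\rho$. The Hessian of its first term is uniformly positive where $\frac12\leq\sqrt{s^2+\rho^2}\leq2$. The second derivative of $(1+\rho^q)^{1/q}$ is $(q-1)\rho^{q-2}(1+\rho^q)^{\frac1q-2}$. Hence
\begin{equation}\label{eq:Phi}
\det D^2\Phi\geq c\,\rho^{q-2}\qquad\text{if }\rho>0\text{ and }\tfrac12\leq\max(|s|,\rho)\leq1 .
\end{equation}

\begin{definition}[Barrier construction]\label{def:barrier}
Let $\delta_j=2^{-jq/2}$. A positive sequence $\{L_j\}_{j\geq0}$ is \emph{admissible} if
\[
\tfrac12L_j\leq L_{j+1}\leq L_j\qquad\text{and}\qquad\sum_{j\geq0}2^j\delta_jL_j<\infty .
\]
Given such a sequence and a constant $V>0$, we define
\[
\varphi_j(y)=L_j\delta_j\,\Phi\Big(\frac{y_1}{L_j},2^j\rho\Big),\qquad\varphi=\sum_{j\geq0}\varphi_j,\qquad\underline v(y,t)=\varphi(y)+(1-Vt)\rho .
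\]
We also set $\cR=\{|y_1|\leq L_0,\ \rho\leq1\}$.
\end{definition}

Each $\varphi_j$ is a nonnegative convex function on $\R^n$. It vanishes at the origin and has Lipschitz constant at most $C(\delta_j+2^j\delta_jL_j)$. So $\varphi$ is nonnegative, convex, and globally Lipschitz, with $\varphi(0)=0$.

\begin{lemma}[Subsolution]\label{lem:sub}
The following holds if $V$ is large. Let $\tilde v$ be the support function of a smooth solution in the chart, and let $0<t\leq\frac1{2V}$. If $\tilde v(\cdot,t)-\underline v(\cdot,t)$ has a local minimum at a point $y\in\cR$, then $\tilde v_t>\underline v_t$ at $(y,t)$.
\end{lemma}

\begin{proof}
We have $\rho>0$ at $y$. Indeed, $\varphi$ is convex and $1-Vt\geq\frac12$, so no smooth function touches $\underline v$ from above at a point of $\{\rho=0\}$.

Let $j$ be the largest index with $|y_1|\leq L_j$ and $\rho\leq2^{-j}$. Since $L_{j+1}\geq L_j/2$, the inequality \eqref{eq:Phi} applies at $(y_1/L_j,2^j\rho)$. Hence the Hessian determinant of $\varphi_j$ in the two variables $(y_1,\rho)$ is at least
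\[
(2^j\delta_j)^2\,c\,(2^j\rho)^{q-2}=c\,\rho^{q-2}.
\]
In the remaining $n-2$ directions, the Hessian of $\varphi_j+(1-Vt)\rho$ has the eigenvalue $(1-Vt+\bd_\rho\varphi_j)/\rho\geq1/(2\rho)$. The convex function $\varphi-\varphi_j$ has a supporting affine function at $y$, so the minimum condition implies $D^2\tilde v\geq D^2\big(\varphi_j+(1-Vt)\rho\big)$. Therefore
\[
\det D^2\tilde v\geq c\,\rho^{q-n}=c\,\rho^{-\frac1\alpha}.
\]
By \eqref{eq:chart}, we get $-\tilde v_t\leq C\rho$, where $C$ depends only on $n,\alpha,f,\chi$, and $L_0$. Since $-\underline v_t=V\rho$, any $V>C$ has the required property.
\end{proof}

\begin{theorem}[Waiting time]\label{thm:wait}
Let $q>1$, and let $\{L_j\}$ be admissible. There are a solution $\Sigma_t$ and a time $t_0\in(0,T)$ such that, for $0\leq t\leq t_0$, the origin lies on $\Sigma_t$ and
\begin{equation}\label{eq:ridge}
\hat\Sigma_t\subset\Big\{(x,z):z\geq\frac{L_j}4\big(|x_1|-3\delta_j\big)_+\ \text{ for all }j\Big\}.
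\end{equation}
\end{theorem}

\begin{proof}
Let $\bar v=\varphi+2\rho+(|y_1|-L_0/2)_+$. For a large constant $z_0$, define
\[
\hat\Sigma_0=\{(x,z):\ \langle x,y\rangle-\bar v(y)\leq z\leq z_0\ \text{ for all }y\in\R^n\}.
\]
This convex set is compact because $\bar v$ is Lipschitz. It has interior points because $\bar v\geq c|y|-C$. Its support function satisfies $v(\cdot,0)\leq\bar v$. For large $z_0$ equality holds on $\cR$, as one sees by taking $x\in\bd\bar v(y)$ and $z=\langle x,y\rangle-\bar v(y)$.

At $y=\pm\frac14L_je_1$ we have $\varphi_i=0$ for $i\leq j$, and $\varphi_i\leq\frac14L_j\delta_i$ for $i>j$. Since $\sum_{i>j}\delta_i\leq3\delta_j$, it follows that $\bar v(y)\leq\frac34L_j\delta_j$. Together with $\bar v(0)=0$, this proves \eqref{eq:ridge} for $t=0$, and hence for all $t$.

Fix $V$ as in Lemma \ref{lem:sub}. On $\bd\cR$ we have $\bar v>\varphi+\rho\geq\underline v$. By continuity, there is $0<t_0<\min(T,\frac1{2V})$ such that $v>\underline v$ on $\bd\cR\times[0,t_0]$. Consider a smooth solution whose initial body contains $\hat\Sigma_0$ in its interior. Its support function satisfies $\tilde v\geq v$, and $\tilde v>\underline v$ on $\cR$ at $t=0$. A first zero of $\tilde v-\underline v$ in $\cR\times[0,t_0]$ would be an interior spatial minimum with $\tilde v_t\leq\underline v_t$. Lemma \ref{lem:sub} excludes this. Passing to the limit, we obtain
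\[
v\geq\underline v\geq0\qquad\text{on }\cR\times[0,t_0].
\]
On the other hand, $v(0,t)\leq\bar v(0)=0$. Thus $v(0,t)=0$, and $0$ is a subgradient of $v(\cdot,t)$ at $y=0$. This means that the origin lies on $\Sigma_t$.
\end{proof}

\begin{remark}[Persistent edges]\label{rmk:edge}
If $q>2$, the constant sequence $L_j=1$ is admissible. Then $0\in\hat\Sigma_t\subset\{z\geq|x_1|/4\}$ for $t\leq t_0$, so $\Sigma_t$ is not of class $C^1$. This is a parabolic counterpart of Pogorelov's singular example, and it agrees with the critical power found in \cite{DS}.
\end{remark}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Let $\Sigma^i_t$ be smooth approximations as in Definition \ref{def:sol}. Their initial diameters and extinction times converge. By Lemma \ref{lem:pinch} and Theorem \ref{thm:modulus}, for large $i$ they satisfy \eqref{eq:main} with a constant independent of $i$. Let $\nu$ be any outward unit normal of a supporting hyperplane at $X\in\Sigma_t$. The point of $\hat\Sigma^i_t$ nearest to $X+\nu$ converges to $X$, and its normal converges to $\nu$. So \eqref{eq:main} holds on $\Sigma_t$ for every choice of supporting normals, with $\omega(0)=0$. Taking $X=X'$ shows that the normal is unique. Hence $\Sigma_t$ is of class $C^1$.

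(b) Since $\omega(5r)\leq C\omega(r)$, we can choose integers $J_k\to\infty$ with
\[
\tilde\omega(5\delta_{J_k})\leq4^{-k}\omega(\delta_{J_k}).
\]
We define
\[
L_j=\sum_{k\geq1}2^{-k}\,\omega(\delta_{J_k})\min(1,2^{J_k-j}).
\]
The sum $\sum_j2^j\delta_j\min(1,2^{J-j})$ is at most $C2^{J(1-q/2)}$ if $q<2$, and it equals $J+2$ if $q=2$. In both cases it is at most $C/\omega(\delta_J)$. Hence $\{L_j\}$ is admissible.

Let $\Sigma_t$ be the solution from Theorem \ref{thm:wait}, and let $0<t\leq t_0$. By part (a), near the origin $\Sigma_t$ is the graph of a $C^1$ function $u\geq0$ with $u(0)=0$ and $Du(0)=0$. For large $j$, \eqref{eq:ridge} gives $u(4\delta_je_1)\geq L_j\delta_j/4$. By the mean value theorem, $|Du|\geq L_j/16$ at a point of the graph within distance $5\delta_j$ of the origin. If \eqref{eq:main} held with $\tilde\omega$, then $L_j\leq C\tilde\omega(5\delta_j)$ for large $j$. Taking $j=J_k$ would give
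\[
2^{-k}\omega(\delta_{J_k})\leq L_{J_k}\leq C\,4^{-k}\omega(\delta_{J_k}),
\]
which is false for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
We use the reduction to the flow from \cite{CKL}. Let $\Sigma$ be the boundary of the body, and put $\alpha=\frac1{1-p}$ and $f=g^\alpha$. Then $q=n+p-1\in(1,2]$. Let $\lambda(t)$ solve $\lambda'=-\lambda^{-n\alpha}$ with $\lambda(0)=1$. By Theorem \ref{thm:main}, it suffices to show that $\lambda(t)\Sigma$ is the solution starting from $\Sigma$ for small $t$.

Let $\tilde h$ be the support function of a smooth solution, with speed $\tilde s=f\tilde K^\alpha>0$, and let $0<\epsilon<1$. The set $\{h=0\}$ has $\sigma$-measure zero, and $d\mathcal S=gh^{p-1}d\sigma$ on its complement. We use the standard fact that Monge-Amp\`ere inequalities in the sense of Aleksandrov also hold in the viscosity sense.

Suppose that $\tilde h(\cdot,(1-\epsilon)t)>\lambda h$ initially, and that the two functions first touch at $\nu\in\Sn$. Then $h(\nu)>0$. Otherwise $gh^{p-1}$ would tend to infinity at $\nu$, and no smooth function could touch $h$ from above there. The contact in space gives $\tilde s\leq\lambda^{-n\alpha}h(\nu)$, while the contact in time gives $(1-\epsilon)\tilde s\geq\lambda^{-n\alpha}h(\nu)$. This is a contradiction.

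Suppose next that $\tilde h(\cdot,(1+\epsilon)t)<\lambda h$ initially. At a first contact, the time derivatives give $(1+\epsilon)\tilde s\leq\lambda^{-n\alpha}h(\nu)$. So $h(\nu)>0$, and the contact in space gives $\tilde s\geq\lambda^{-n\alpha}h(\nu)$. This is again a contradiction.

Letting $\epsilon\to0$, we see that $\lambda(t)\Sigma$ stays between the inner and the outer smooth approximations. By Definition \ref{def:sol}, it is the solution starting from $\Sigma$.
\end{proof}

\end{document}
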